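\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\code}[1]{\centerline{\framebox{\begin{minipage}{5.9in}#1\end{minipage}}}}

\title{Deterministic Fully Dynamic $(1+\epsilon)\Delta$ Vertex Colouring\\ in Subpolynomial Worst Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how quickly a proper vertex colouring can be repaired after an edge insertion or deletion, in a graph with $n$ nodes and maximum degree at most $\Delta$. Bhattacharya, Chakrabarty, Henzinger and Nanongkai [SODA 2018] showed that $(1+o(1))\Delta$ colours can be maintained deterministically in polylogarithmic amortised time. For worst case time, the trivial $O(\Delta)$ has remained the best deterministic bound, even if $O(\Delta)$ colours are allowed. Among randomised algorithms that withstand an adaptive adversary, the best worst case bound is the $\tilde O(\sqrt n)$ of Gil and Halld\'orsson [SODA 2027], which holds for $\Delta+1$ colours.

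We show that polynomial worst case time can be avoided with almost the same number of colours. We give a deterministic algorithm that maintains an explicit colouring with $\lceil(1+o(1))\Delta\rceil$ colours in $n^{o(1)}$ worst case update time. For all constants $\epsilon,\delta>0$, it can maintain $\lceil(1+\epsilon)\Delta\rceil$ colours in $O(\Delta^{\delta}\polylog n)$ worst case update time.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A colouring of the nodes of a graph is {\em proper} if no edge joins two nodes of the same colour. In the dynamic colouring problem, a graph on $n$ nodes starts with no edges and undergoes edge insertions and deletions. Its degrees never exceed a known bound $\Delta\le n$. We must keep a proper colouring in an array, using few colours and little time per update. The trivial algorithm uses $\Delta+1$ colours: when a new edge creates a conflict, it scans the neighbours of one endpoint and picks a free colour. This takes $O(\Delta)$ time, which can be linear in $n$.

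Much faster algorithms are known. If the updates are fixed in advance, then randomised algorithms maintain $\Delta+1$ colours in $O(\log\Delta)$~\cite{BCHN}, and even $O(1)$~\cite{BGKLS,HP}, expected amortised time. If an {\em adaptive} adversary chooses each update after seeing the current colouring, then the randomised amortised bound for $\Delta+1$ colours has dropped from $\tilde O(n^{8/9})$~\cite{BRW} to $\tilde O(n^{2/3})$~\cite{FH} and then to $\tilde O(\sqrt n)$~\cite{AY,GH}. Without randomisation, Bhattacharya, Chakrabarty, Henzinger and Nanongkai~\cite{BCHN} maintain $(1+o(1))\Delta$ colours in $\polylog\Delta$ amortised time.

Far less is known if {\em every} update must be fast. The analysis in~\cite{BCHN} bounds the total length of all cascades of recolourings, but not the length of any one of them. As far as we know, no deterministic algorithm with $O(\Delta)$ colours has worst case update time $o(\Delta)$.\footnote{The $\tilde O(\sqrt\Delta)$ worst case bound for $O(\Delta)$ colours in~\cite{BM} is for {\em edge} colouring.} Against an adaptive adversary, the best worst case bound is the randomised $\tilde O(\sqrt n)$ of Gil and Halld\'orsson~\cite{GH} for $\Delta+1$ colours, and we know of no better one for $O(\Delta)$ colours. The gap between amortised and worst case time is thus polynomial.

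Dynamic vertex cover once had a similar gap. Bhattacharya, Henzinger and Nanongkai~\cite{BHN} closed it using {\em shadow-levels}, which let a node carry out an expensive change a few edges at a time. We adapt their idea to colouring.

\paragraph{Our result.} We reduce the gap to a subpolynomial factor.

\begin{theorem}
\label{th:colouring}
For every $\epsilon\in(0,1]$ and every integer $h\ge1$, a deterministic algorithm maintains a proper colouring with $\lceil(1+\epsilon)\Delta\rceil$ colours in worst case update time
\[
O\big(\Delta^{1/(h+1)}\cdot(\log n)^{c}\big),\qquad\text{where } c=(2h/\epsilon)^{O(h^2)}.
\]
Each update recolours at most $(\log n)^c$ nodes. The constants hidden by $O(\cdot)$ are absolute.
\end{theorem}

If we take $\epsilon=1/\log\log n$ and $h=\lceil(\log\log n)^{1/3}\rceil$, then $\log c=o(\log\log n)$, and so $(\log n)^c=n^{o(1)}$.

\begin{corollary}
A proper colouring with $\lceil(1+o(1))\Delta\rceil$ colours can be maintained deterministically in $n^{o(1)}$ worst case update time.
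\end{corollary}

The exponent $c$ is very large. It becomes moderate if we spend more colours.

\begin{theorem}
\label{th:coarse}
For every integer $h\ge1$, a deterministic algorithm maintains a proper colouring with $501^h\Delta$ colours in $\Delta^{1/(h+1)}\cdot(\log n)^{O(h)}$ worst case update time.
\end{theorem}

We do not reach polylogarithmic worst case time, and we do not reach $\Delta+1$ colours. The proofs are self-contained, and they apply to update sequences of any length.

\section{A high level overview of our algorithm}
\label{sec:overview}

This section is informal. It also records where our ingredients come from.

\paragraph{Splitting the palette.} As in the deterministic algorithm of~\cite{BCHN}, a colour is a tuple that is determined one coordinate at a time. Give each node a {\em label} in $\{1,\dots,\lambda\}$, and reserve a separate palette for each label. Only edges between equal labels can now cause conflicts. If each node has at most $(1+\eta)\Delta/\lambda$ such edges, then we can recurse on them. After $h$ rounds with $\lambda\approx\Delta^{1/(h+1)}$ and $\eta\approx\epsilon/h$, the degrees are about $\lambda$ and the trivial algorithm is fast. A node that has too many neighbours with its own label {\em moves} to a less popular label.

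\paragraph{Example: A cascade of moves.} A move takes about $\Delta$ time. This is affordable when the move is caused by insertions, since about $\eta\Delta/\lambda$ of them are needed. But a move also adds one to the count of about $\Delta/\lambda$ neighbours, each of which tolerates only $\eta\Delta/\lambda$ such increments. On average, then, one move can provoke $1/\eta$ others.

We could let each count exceed $\Delta/\lambda$ by a large constant factor, so that cascades die out on average. Two problems remain. Many nodes may be waiting just below their thresholds, and then a single update still releases a long cascade. Moreover, we lose a constant factor in the number of colours in every round.

\paragraph{Shadow moves.} For the first problem we turn to~\cite{BHN}. There, a node that has to change its level presents the new level to its edges one by one, as a shadow-level. Its neighbours absorb the change in small portions, and each portion creates at most one new dirty node.

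We also make a node deliver the effect of a move in portions, before the move takes place. Every node has a {\em debt}, and its neighbour list is cut into $L=\Theta(\log n)$ chunks. The node pays off one unit of debt by charging a small amount to each node in its next chunk. It moves only when it has gone through all $L$ chunks. We always serve the largest debt, as in the greedy strategy for cup games~\cite{DS}. This keeps all debts below $L$, so that the backlog is at most one move per node. As a result, the neighbours of a node $w$ move only $O(\Delta)$ times in total between two moves of $w$.

Unlike a shadow-level, our advance charge does not name the destination. The new label is selected at the last moment, using multiplicative weights in the manner of~\cite{Rag,AAFPW}. The weights ensure that only about a $1/(\eta\lambda)$ fraction of the moves around $w$ land on the label of $w$.

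\paragraph{Hierarchical partition.} For the second problem, we first place the nodes in $q$ {\em levels} so that each node has only $O(\Delta/q)$ neighbours in its own level. Reducing colouring to such a partition is familiar from distributed algorithms~\cite{BEK}. A node may take a colour that is used by neighbours in lower levels, who must then recolour themselves, as in the randomised algorithms of~\cite{BCHN,GH}. A node now has three kinds of neighbours, and we treat them differently.
\begin{itemize}
\item {\em Higher} neighbours use up its palette, so their number must be split with a loss of only $1+\eta$. The node reacts strongly to their moves. These reactions travel downward, and so they stop after $q$ levels.
\item Neighbours in the {\em same} level also use up its palette, but there are few of them. With shadow moves we lose a factor $O(1/\eta)$ per round, and a large $q$ pays for all $h$ rounds.
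\item {\em Lower} neighbours affect only the running time. We can lose a polylogarithmic factor, so the node reacts to their moves very weakly.
\end{itemize}

\paragraph{The algorithm in a nutshell.} Updates are grouped into batches. For each batch, one node pays off one unit of debt, and so at most one label changes. While the next batch arrives, we build a copy of that node under its new label edge by edge, switch to it, and take the old copy apart. This turns a dynamic graph into another dynamic graph of much smaller degree, with polylogarithmic worst case overhead in the number of updates. We stack $h$ such structures, much as~\cite{Chr} stacks degree-splitters for edge colouring.

\section{Preliminaries}
\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$, take logarithms to base $2$, and assume $n\ge4$. We use a word RAM with words of $O(\log n)$ bits. All dynamic graphs start with no edges.

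Let $G=(X,E)$ be a dynamic graph in which every node $v$ has a {\em fixed} level $\ell(v)\in[q]$. A neighbour $u$ of $v$ is an {\em upper neighbour}, a {\em peer} or a {\em lower neighbour} of $v$ according as $\ell(u)$ is greater than, equal to or less than $\ell(v)$. We call these the three {\em types} of neighbours. The graph is {\em $(U,S,T)$-bounded} if every node always has at most $U$ upper neighbours, $S$ peers and $T$ lower neighbours.

\begin{definition}
\label{def:shadow}
A {\em labelling} is a map $p:X\to[\lambda]$. The pairs $(v,i)\in X\times[\lambda]$ are the {\em copies} of $v$. The {\em lift} $p(e)$ of an edge $e=(u,v)$ is the edge between the copies $(u,p(u))$ and $(v,p(v))$. A {\em shadow graph} for $p$ is a graph $\widehat G$ on $X\times[\lambda]$ that contains $p(E)=\{p(e):e\in E\}$. Its {\em inner graph} consists of the edges whose endpoints have the same second coordinate. In the inner graph, each copy of $v$ has level $\ell(v)$.
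\end{definition}

The next observation is immediate from the definition.

\begin{observation}
\label{ob:combine}
If $\chi$ properly colours $\widehat G$, then $v\mapsto\chi(v,p(v))$ properly colours $G$. If $\chi$ properly colours the inner graph, then $v\mapsto\big(p(v),\chi(v,p(v))\big)$ properly colours $G$.
\end{observation}

Our main technical result is as follows. Its parameters are integers or fractions with $O(\log N)$ bits.

\begin{theorem}
\label{th:main}
Let $G=(X,E)$ be $(U,S,T)$-bounded with $q$ levels. Let $N\ge|X|$ and $L=8\lceil\log N\rceil$. Let $\lambda\ge2$, $1/\eta\ge1$ and $\gamma$ be integers, put $A=\gamma^q$, and suppose that
\begin{equation}
\label{eq:hyp}
S\le U\le T,\qquad \gamma\ge\frac{2000\,L\,T}{\eta^2S},\qquad 10\lambda A\le S\le N.
\end{equation}
Then we can deterministically maintain a labelling $p:X\to[\lambda]$ and a shadow graph $\widehat G$ for $p$ with these properties.
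\begin{enumerate}
\item[(a)] If the degrees in $G$ never exceed $D$, then the degrees in $\widehat G$ never exceed $D+1$.
\item[(b)] The inner graph is $(U',S',T')$-bounded, where
\[
U'=(1+\eta)\frac U\lambda,\qquad S'=\frac{500}{\eta}\cdot\frac S\lambda,\qquad T'=A\cdot\frac T\lambda .
\]
\item[(c)] In the worst case, an update of $G$ takes $O(\lambda A^2)$ time, changes $O(A^3)$ edges of the inner graph, and changes at most one label.
\end{enumerate}
The graph $\widehat G$ starts with no edges, and (a) and (b) hold after every single change to it.
\end{theorem}

\subsection{From shadow graphs to colourings.}

We first derive the results of Section~\ref{sec:intro} from Theorem~\ref{th:main}. The following lemma handles the graph of small degree at the bottom of the recursion.

\begin{lemma}
\label{lm:bottom}
Let $G$ be $(U,S,T)$-bounded with $q$ levels and at most $N$ nodes, where $0<S\le U\le T$. Let $P\ge U+2S$ be an integer. We can maintain a proper $P$-colouring of $G$ with at most $(1+T/S)^q$ recolourings per update, each of which takes $O((P+T)\log N)$ time.
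\end{lemma}

\begin{proof}
Define RECOLOUR$(v)$ as follows. At least $S$ colours are used by no upper neighbour and no peer of $v$. One of them is used by at most $T/S$ lower neighbours. Give this colour to $v$, and call RECOLOUR$(w)$ for each of these lower neighbours $w$. The recursion has at most $q$ layers, so there are at most $(1+T/S)^q$ calls. Each call scans $O(T)$ neighbours and $P$ colours.

We claim that after RECOLOUR$(v)$ there is no monochromatic edge at $v$, and no monochromatic edge that was not monochromatic before. We use induction on $\ell(v)$. Just after $v$ takes its colour, every monochromatic edge at $v$ leads to one of the nodes $w$. By induction, the call on $w$ repairs that edge, and no recursive call leaves a new monochromatic edge. The claim follows. So it suffices to call RECOLOUR on one endpoint whenever a monochromatic edge is inserted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:colouring}]
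After decreasing $\epsilon$ by a factor of at most two, we may assume that $1/\epsilon$ is an integer. Put $N=n^2$, $L=8\lceil\log N\rceil$, $\lambda=\lfloor\Delta^{1/(h+1)}\rfloor$, and
\[
\eta=\frac{\epsilon}{8h},\qquad q=\frac{2000}{\epsilon}\Big(\frac{500}{\eta}\Big)^h,\qquad
\gamma_0=\frac{2000Lq}{\eta^2},\qquad A_j=\gamma_j^{\,q},\qquad\gamma_{j+1}=\gamma_jA_j .
\]
Let $Q=\gamma_{h+1}=\gamma_0^{(q+1)^{h+1}}$. We have $q=(2h/\epsilon)^{O(h)}$ and $\gamma_0\le(2h/\epsilon)^{O(h)}\log n$. Hence $Q^{O(h)}\le(\log n)^c$ for some $c=(2h/\epsilon)^{O(h^2)}$. It is therefore enough to achieve update time $(\lambda+1)Q^{O(h)}$ with $Q^{O(h)}$ recolourings. If $\lambda<Q$, then $\Delta<Q^{h+1}$, and the trivial algorithm does so with $\Delta+1\le\lceil(1+\epsilon)\Delta\rceil$ colours. From now on, assume that $\lambda\ge Q$.

\medskip\noindent{\em Creating the levels.} Let $V$ be the node set of the input graph. View this graph as a $(\Delta,\Delta,\Delta)$-bounded graph with a single level. Apply Theorem~\ref{th:main} to it with $q$ labels, with $1$ in place of $\eta$, and with $\gamma=A=2000L$. Condition~\eqref{eq:hyp} holds because $\Delta\ge Q\ge10\gamma_0$. Let $F_0$ be the {\em whole} shadow graph, and give its node $(v,i)$ the level $i$. Two neighbours in $F_0$ are peers exactly when they are joined by an inner edge. So by (a) and (b), the graph $F_0$ is $(U_0,S_0,T_0)$-bounded, with
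\[
U_0=T_0=\Delta+1,\qquad S_0=500\Delta/q .
\]

\noindent{\em Splitting the palette.} For $j=0,\dots,h-1$, apply Theorem~\ref{th:main} to $F_j$ with the parameters $\lambda,\eta,\gamma_j$. Let $F_{j+1}$ be the resulting {\em inner} graph. It is $(U_{j+1},S_{j+1},T_{j+1})$-bounded, where
\[
U_{j+1}=(1+\eta)U_j/\lambda,\qquad S_{j+1}=500S_j/(\eta\lambda),\qquad T_{j+1}=A_jT_j/\lambda .
\]
We check the hypotheses.
\begin{itemize}
\item For $j\le h$, the graph $F_j$ has $nq\lambda^j\le n\lambda^{h+1}\le N$ nodes.
\item For $j\le h$, the choice of $q$ gives $\lambda^jS_j\le\lambda^hS_h=\epsilon\Delta/4\le\lambda^jU_j$. So $S_j\le U_j$ and $S_j\le N$. Also $U_j\le T_j$, since every $A_i$ is at least $2$.
\item We have $T_0/S_0\le q$ and $T_{j+1}/S_{j+1}\le A_jT_j/S_j$. By induction, $\gamma_j\ge2000LT_j/(\eta^2S_j)$ for all $j\le h$.
\item For $j<h$, we have $\Delta/\lambda^j\ge\lambda^2$ and $qA_j\le\gamma_{j+1}\le Q\le\lambda$. So $S_j\ge500\lambda^2/q\ge10\lambda A_j$.
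\end{itemize}
All these parameters have $O(\log n)$ bits, since each of $\lambda^h$, $(1+1/\eta)^h$, $q$ and $A_0\cdots A_{h-1}$ is at most $\Delta$.

\medskip\noindent{\em Colouring $F_h$.} Let $B=\Delta/\lambda^h$ and $P=\lfloor(1+\epsilon)B\rfloor$. Note that $12/\epsilon\le\lambda\le B\le2^{h+1}\lambda$. Since $(1+\eta)^h\le1+\epsilon/4$ and $S_h=\epsilon B/4$, we get
\[
U_h+2S_h\le(1+\epsilon/4)B+2+\epsilon B/2\le(1+\epsilon)B-1\le P .
\]
So Lemma~\ref{lm:bottom} maintains a proper $P$-colouring of $F_h$. We have $(1+T_h/S_h)^q\le\gamma_h^{\,q}\le Q$ and $T_h\le QB$. An update of $F_h$ therefore causes at most $Q$ recolourings and takes $\lambda Q^{O(1)}$ time.

By Observation~\ref{ob:combine}, applied $h+1$ times, we obtain a proper colouring of the input graph with $\lambda^hP\le(1+\epsilon)\Delta$ colours.

\medskip\noindent{\em Update time.} An input update takes $O(qL^2)=O(Q)$ time in the first structure, and so it causes $O(Q)$ updates of $F_0$. For $j<h$, an update of $F_j$ takes $O(\lambda Q^2)$ time and causes $O(Q^3)$ updates of $F_{j+1}$. Altogether we spend $\lambda Q^{O(h)}$ time, and we change $Q^{O(h)}$ labels and colours in all the structures combined. Each of these changes concerns a tuple whose first coordinate is some $v\in V$, and it can affect the output colour of $v$ only. We recompute that colour by following $h+1$ labels, and write it to the output array.
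\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:coarse}]
Take $N$, $L$ and $\lambda$ as above, and let $A=2000L$. If $\lambda<10A$, then $\Delta=(\log n)^{O(h)}$ and we use the trivial algorithm. Otherwise, let $F_0$ be the input graph with a single level, and put $S_j=(500/\lambda)^j\Delta$. For $j<h$, apply Theorem~\ref{th:main} to $F_j$ with $U=S=T=S_j$, $\eta=1$ and $\gamma=A$. This is allowed because $10\lambda A\le\lambda^2\le S_j\le\Delta$. All neighbours are peers, so the inner graph $F_{j+1}$ has maximum degree at most $S_{j+1}$.

Run the trivial algorithm on $F_h$. By Observation~\ref{ob:combine}, we use at most $\lambda^h(S_h+1)\le501^h\Delta$ colours. Each round multiplies the number of updates by $O(A^3)$, and $S_h=2^{O(h)}\lambda$. So the update time is $\lambda(\log n)^{O(h)}$.
\end{proof}

It remains to prove Theorem~\ref{th:main}. Its notation is in force from here on.

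\subsection{Parameters.}

We define
\[
\Gamma=\gamma^{q-1},\qquad I=\frac{\eta S}{8\lambda},\qquad\tau=\Big\lfloor\frac S{\lambda A}\Big\rfloor,\qquad\mu=\frac9{\eta\lambda},
\]
and four {\em rates}
\[
\omega_0=\frac{2L}{I},\qquad\omega_\downarrow=\frac{216L}{\eta^2U},\qquad\omega_==\frac L{16S},\qquad\omega_\uparrow=\frac1{8U\Gamma}.
\]

\begin{observation}
\label{ob:par}
\begin{enumerate}
\item[(i)] We have $\tau\ge10$, $\Gamma\le N$, $L\le I$ and $2\tau+1\le I$.
\item[(ii)] We have $(2\tau+1)\,\omega_0\le1/(8\Gamma)$ and $T\omega_\downarrow\le\gamma/8$.
\item[(iii)] All four rates are at most $1$.
\end{enumerate}
\end{observation}

\begin{proof}
By~\eqref{eq:hyp}, we have $2000L/\eta^2\le\gamma\le A\le S/(10\lambda)$ and $S\le N$. This gives $\tau\ge10$, $\Gamma\le N$ and $I\ge\eta A\ge L$. It also gives $2\tau+1\le3S/(\lambda A)\le I$. Next,
\[
(2\tau+1)\,\omega_0\le\frac{3S}{\lambda A}\cdot\frac{16L\lambda}{\eta S}=\frac{48L}{\eta\gamma\Gamma}\le\frac1{8\Gamma},
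\qquad
T\omega_\downarrow\le\frac{216LT}{\eta^2S}\le\frac\gamma8 .
\]
Finally, (iii) follows from (ii) and from $L\le\gamma\le S\le U\le T$.
\end{proof}

\subsection{Dirty nodes.}

The updates of $G$ are grouped into {\em batches} of $\tau$ consecutive updates. Every node $v$ has a {\em debt} $y(v)\ge0$, which is initially $0$. To {\em charge} $x$ to $v$ is to add $x$ to $y(v)$. The node is {\em dirty} if $y(v)\ge1$. In contrast with~\cite{BHN}, many nodes may be dirty at once, and a node may stay dirty for a long time.

\subsection{Data structures.}

Apart from its debt and its neighbour list, a node $v$ keeps the following.
\begin{enumerate}
\item A label $p(v)$, initially $1$.
\item A counter $r(v)\in\{0,\dots,L\}$, initially $0$.
\item A list of nodes cut into $L$ {\em chunks}, initially all empty. This list records the peers of $v$ at the time of its latest move. Edge updates do not alter it.
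\item Three positive integer {\em weights}, one for each type of neighbour, initially $1$.
\end{enumerate}
If $v$ is a neighbour of $w$, then $\varphi_v(w)$ denotes the weight of $w$ for the type that $v$ has as a neighbour of $w$. For example, all upper neighbours $v$ of $w$ share the same weight $\varphi_v(w)$.

A {\em phase} consists of $N^2$ consecutive batches. At the start of each phase, all weights are reset to $1$.

We store everything in balanced search trees, where a missing key stands for the initial value. So no preprocessing is needed, and each access takes $O(\log N)$ time. One further tree orders the nodes by debt. To reset the weights, we start a new tree and free one entry of the old tree per batch. The old tree has at most $3N$ entries, so it is gone before the phase ends. Lemmas~\ref{lm:weights} and~\ref{lm:debt} will show that weights and debts need only $O(\log N)$ bits.

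\section{The subroutine CHOOSE-LABEL$(v)$}
\label{sec:choose}

This subroutine is shown in Figure~\ref{fig:choose}. A call to it is a {\em move} of $v$, even if the label of $v$ does not change. The move {\em hits} a neighbour $w$ if the chosen label equals $p(w)$.

\begin{figure}[htbp]
\code{
\begin{enumerate}
\item For $i\in[\lambda]$, let $a_i$, $b_i$ and $d_i$ be the numbers of upper neighbours, peers and lower neighbours of $v$ that have label $i$. Let $z_i$ be the sum of $\varphi_v(w)$ over all neighbours $w$ with label $i$. Let $Z=\sum_iz_i$.
\item Find $i$ with $a_i\le(1+\eta/2)U/\lambda$, \ $b_i\le\mu S$, \ $d_i\le\mu T$ and $z_i\le\mu Z$. Set $p(v)\leftarrow i$.
\item {\sc For} each neighbour $w$ of $v$:\\
\hspace*{1.5em}{\sc If} $p(w)=i$, {\sc Then} $\varphi_v(w)\leftarrow\lceil2\varphi_v(w)/(1+\mu)\rceil$,\\
\hspace*{1.5em}{\sc Else} $\varphi_v(w)\leftarrow\lceil\varphi_v(w)/(1+\mu)\rceil$.
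\end{enumerate}}
\caption{\label{fig:choose} CHOOSE-LABEL$(v)$.}
\end{figure}

\begin{lemma}
\label{lm:choose}
A label as required in step~2 always exists. The subroutine takes $O(T\log N)$ time.
\end{lemma}

\begin{proof}
Since $\sum_ia_i\le U$, fewer than $\lambda/(1+\eta/2)\le(1-\eta/3)\lambda$ labels violate the first condition. In the same way, each of the other three conditions is violated by at most $1/\mu=\eta\lambda/9$ labels. So fewer than $\lambda$ labels violate some condition. The time bound holds because $v$ has at most $3T$ neighbours and $\lambda\le T$.
\end{proof}

\section{The subroutine FIX-DIRTY-NODE$(v)$}
\label{sec:fix}

A call to this subroutine pays off one unit of the debt of $v$ and carries out one of the $L$ portions of its next move. See Figure~\ref{fig:fix}. Note the timing of the charges. Peers are charged in advance, one chunk per call. Upper and lower neighbours are charged at the moment of the move.

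\begin{figure}[htbp]
\code{
\begin{enumerate}
\item Set $y(v)\leftarrow y(v)-1$ and $r(v)\leftarrow r(v)+1$.
\item Charge $\omega_=$ to every node in chunk number $r(v)$ of $v$.
\item {\sc If} $r(v)=L$, {\sc Then}
\begin{enumerate}
\item Call CHOOSE-LABEL$(v)$.
\item Charge $\omega_\downarrow$ to every lower neighbour and $\omega_\uparrow$ to every upper neighbour of $v$.
\item Replace the chunks of $v$ by a partition of its current peers into $L$ chunks, each of size at most $\lceil S/L\rceil$. Set $r(v)\leftarrow0$.
\end{enumerate}
\end{enumerate}}
\caption{\label{fig:fix} FIX-DIRTY-NODE$(v)$.}
\end{figure}

Levels are fixed, so a node in a chunk of $v$ is never an upper or lower neighbour of $v$. Hence a call charges each node at most once. By Lemma~\ref{lm:choose}, it takes $O(T\log N)$ time.

\section{Handling the insertion or deletion of an edge}
\label{sec:update}

\paragraph{Computing the labels.} Each complete batch is passed to the subroutine in Figure~\ref{fig:batch}. This subroutine and those of Sections~\ref{sec:choose} and~\ref{sec:fix} work on a private copy of the graph and of the labels. Let $G_k$ and $p_k$ be the graph and the labelling that they hold after batch $k$. Here $G_0$ has no edges and $p_0$ is constant. There is at most one move per batch, so $p_k$ and $p_{k-1}$ differ on at most one node.

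\begin{figure}[htbp]
\code{
\begin{enumerate}
\item Apply the updates of the batch in order. For each insertion, charge $\omega_0$ to both endpoints.
\item Charge $\omega_0$ to the next node in a fixed cyclic order of $X$.
\item Let $v$ be a node of maximum debt. {\sc If} $v$ is dirty, {\sc Then} call FIX-DIRTY-NODE$(v)$.
\end{enumerate}}
\caption{\label{fig:batch} PROCESS-BATCH.}
\end{figure}

\paragraph{Maintaining the shadow graph.} The output labelling $p$ trails the private one. While batch $k+1$ arrives, for $k\ge1$, we run {\em job $k$} in the background. At any time, one or two labellings are {\em live}. During the first batch only $p_0$ is live. When job $k$ starts, only $p_{k-1}$ is live and $p=p_{k-1}$. The job has four stages.
\begin{enumerate}
\item Run PROCESS-BATCH on batch $k$. If $p_k=p_{k-1}$, then stop. Otherwise, let $v$ be the node on which they differ.
\item Make $p_k$ live as well. Visit the neighbours $u$ of $v$ in increasing order of their names, each time taking the next neighbour in the {\em current} graph $G$. For each of them, add the lift of $(u,v)$ under $p_k$ to $\widehat G$, unless it is already there.
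\item Set $p(v)\leftarrow p_k(v)$. From now on only $p_k$ is live.
\item Delete, one at a time, all edges of $\widehat G$ at the old copy $(v,p_{k-1}(v))$.
\end{enumerate}

\paragraph{Insertion of an edge $e$.} We add $e$ to $G$. Then we add to $\widehat G$ the lift of $e$ under each live labelling.

\paragraph{Deletion of an edge $e$.} We remove from $\widehat G$ the at most two lifts of $e$ that it contains. Then we remove $e$ from $G$.

\medskip\noindent
In both cases we append the update to the current batch and then resume the current job, if there is one. We suspend the job as soon as it has used $CT\log N/\tau$ time or changed $\lceil20T'/\tau\rceil$ inner edges during this update. Here $C$ is a sufficiently large absolute constant. Individual search tree operations are never interrupted.

\paragraph{Analysis of our algorithm.} Theorem~\ref{th:main} follows from the two theorems below. The first concerns only the private labellings, and is proved in Section~\ref{sec:degrees}. The second is proved in Section~\ref{sec:time}.

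\begin{theorem}
\label{th:degrees}
Consider the graph $G_k$ with the labelling $p_k$, for any $k\ge0$. Among the neighbours of a node $w$ that have the same label as $w$, at most $U'-I$ are upper neighbours, at most $S'-I$ are peers, and at most $T'-I$ are lower neighbours.
\end{theorem}

\begin{theorem}
\label{th:time}
For every $k\ge1$, job $k$ finishes by the end of batch $k+1$. After every update, $\widehat G$ is a shadow graph for $p$. Moreover, properties (a), (b) and (c) of Theorem~\ref{th:main} hold.
\end{theorem}

\section{Proof of Theorem~\ref{th:degrees}}
\label{sec:degrees}

In this section, time refers to the sequence of calls to PROCESS-BATCH, and neighbours and labels refer to the private copy. We first bound the debts. This limits how much can happen around a node between two of its moves. We then use the weights to bound the number of hits.

\subsection{Bounding the debts.}

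\begin{lemma}
\label{lm:debt}
At all times, $y(v)\le L$ for every node $v$.
\end{lemma}

\begin{proof}
Let $g(v)=\gamma^{\ell(v)-1}$, so that $1\le g(v)\le\Gamma$. Define
\[
\Phi=\sum_{v\in X}g(v)\,2^{y(v)} .
\]
We show by induction that $\Phi\le2N\Gamma$ at the end of every batch. This is true initially. Recall that $2^x\le1+x$ for $x\in[0,1]$. So if $2^{y(w)}\le M$, then charging a total of $x\le1$ to $w$ raises $\Phi$ by at most $g(w)Mx$.

Consider a batch, and let $M_0$ be the maximum of $2^{y(\cdot)}$ at its start. Steps 1 and 2 of Figure~\ref{fig:batch} charge at most $(2\tau+1)\omega_0\le1/(8\Gamma)$ in total, by Observation~\ref{ob:par}. They therefore raise $\Phi$ by at most $M_0/8$. If no node is dirty afterwards, then $\Phi\le2N\Gamma$ and we are done.

Otherwise, we call FIX-DIRTY-NODE$(v)$ on a node of maximum debt. Let $M=2^{y(v)}$ just before the call, and note that $M\ge M_0$. Step~1 of Figure~\ref{fig:fix} lowers $\Phi$ by $g(v)M/2$. Every other node is charged at most once, by an amount of at most $1$. There are three kinds of charges.
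\begin{itemize}
\item The chunk has at most $\lceil S/L\rceil\le2S/L$ nodes, all at level $\ell(v)$. They raise $\Phi$ by at most $(2S/L)\,\omega_=\,g(v)M=g(v)M/8$.
\item Each lower neighbour $w$ has $g(w)\le g(v)/\gamma$. The lower neighbours raise $\Phi$ by at most $T\omega_\downarrow\,g(v)M/\gamma\le g(v)M/8$, by Observation~\ref{ob:par}.
\item The upper neighbours raise $\Phi$ by at most $U\omega_\uparrow\Gamma M=M/8\le g(v)M/8$.
\end{itemize}
So the call lowers $\Phi$ by at least $g(v)M/8\ge M_0/8$. Hence $\Phi$ does not increase over the batch, and the induction is complete.

At the end of a batch, every node thus has $2^{y(v)}\le2N\Gamma\le2N^2$. Inside a batch, steps 1 and 2 of Figure~\ref{fig:batch} add at most $1/8$ to a debt. During FIX-DIRTY-NODE each debt changes at most once. So $y(v)\le2\log N+2\le L$ at all times.
\end{proof}

\subsection{Counting the events in an epoch.}

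The calls to FIX-DIRTY-NODE$(w)$ in which $w$ moves cut time into intervals, which we call the {\em epochs} of $w$. These calls belong to no epoch of $w$. The first epoch begins when the algorithm starts, and the last one ends at the present moment. The label of $w$ is constant during an epoch.

Fix a node $w$ and one of its epochs. Below, a {\em move of a neighbour} means a move of a node that is adjacent to $w$ at the moment of the move.

\begin{claim}
\label{cl:charge}
The total charge to $w$ during the epoch is at most $2L$.
\end{claim}

\begin{proof}
The epoch contains fewer than $L$ calls to FIX-DIRTY-NODE$(w)$, and each lowers $y(w)$ by one. The debt is nonnegative at the start of the epoch. By Lemma~\ref{lm:debt}, it is at most $L$ at the end.
\end{proof}

\begin{claim}
\label{cl:events}
The epoch contains at most $I$ insertions of edges at $w$, at most $\eta^2U/108$ moves of upper neighbours, and at most $16L\Gamma U$ moves of lower neighbours. It meets at most two phases.
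\end{claim}

\begin{proof}
These three kinds of events charge $\omega_0$, $\omega_\downarrow$ and $\omega_\uparrow$ to $w$, respectively. The three bounds follow by dividing $2L$ by these rates. Similarly, step~2 of Figure~\ref{fig:batch} charges $w$ at most $I$ times in the epoch. It charges $w$ once in every $|X|$ batches, and $I\le N/8$. So the epoch meets at most $(I+1)N+2\le N^2$ batches.
\end{proof}

A peer charges $w$ before its move, possibly in an earlier epoch of $w$. The next claim accounts for this.

\begin{claim}
\label{cl:peers}
The epoch contains at most $34S$ moves of peers.
\end{claim}

\begin{proof}
Consider a move of a peer $u$ during the epoch. Call it {\em announced} if the previous move of $u$ also lies in the epoch and $u$ was adjacent to $w$ at that previous move. In this case $w$ was placed in a chunk of $u$. One of the next $L$ calls to FIX-DIRTY-NODE$(u)$, the last of which contains the present move, then charged $\omega_=$ to $w$. This charge lies in the epoch, and different announced moves correspond to different charges. By Claim~\ref{cl:charge}, there are at most $2L/\omega_==32S$ announced moves.

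Now consider a move of $u$ that is not announced. There are two cases.

\smallskip\noindent{\em Case 1.} The edge $(u,w)$ has been present ever since the epoch began. Then this is the first move of $u$ in the epoch. At the start of the epoch $w$ had at most $S$ peers, so there are at most $S$ such moves.

\smallskip\noindent{\em Case 2.} The latest insertion of $(u,w)$ lies in the epoch. Then this is the first move of $u$ since that insertion, as otherwise it would be announced. By Claim~\ref{cl:events}, there are at most $I\le S$ such moves.

\smallskip\noindent The total is at most $32S+S+S=34S$.
\end{proof}

\subsection{Counting the hits.}

\begin{lemma}
\label{lm:weights}
The sum of all weights never exceeds $N^4$.
\end{lemma}

\begin{proof}
At the start of a phase the sum is at most $3N$. Consider a move that chooses label $i$. The weights that it changes add up to $Z$ beforehand. Afterwards, they add up to at most $(Z+z_i)/(1+\mu)+N$, where the last term accounts for rounding. This is at most $Z+N$, since $z_i\le\mu Z$. A phase contains at most $N^2$ moves, so the sum stays below $3N+N^3\le N^4$.
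\end{proof}

\begin{claim}
\label{cl:hits}
Suppose that the epoch contains $m$ moves of neighbours of one particular type. Then at most $L+\frac32\mu m$ of these moves hit $w$.
\end{claim}

\begin{proof}
Consider the part of the epoch that lies in one phase. Suppose that it contains $m'$ of the moves, and that $s'$ of those hit $w$. These moves are the only events in this part that change the weight of $w$ for the given type. That weight starts at $1$ or more. It is multiplied by at least $2^{s'}(1+\mu)^{-m'}$, and by Lemma~\ref{lm:weights} it ends at $N^4$ or less. Hence
\[
s'\le4\log N+m'\log(1+\mu)\le L/2+\tfrac32\mu m'.
\]
Now sum over the at most two phases that the epoch meets.
\end{proof}

\subsection{Completing the proof.}

Consider the end of batch $k$ and the current epoch of $w$. Let $u$ be a neighbour with the same label as $w$. At least one of the following is true.
\begin{enumerate}
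\item At the start of the epoch, $u$ was already a neighbour of $w$ with this label.
\item The edge $(u,w)$ was inserted during the epoch.
\item During the epoch, $u$ made a move that hit $w$.
\end{enumerate}
For each type, the number of neighbours of the first kind is bounded by step~2 of Figure~\ref{fig:choose}. In the first epoch it is zero. There are at most $I$ neighbours of the second kind, by Claim~\ref{cl:events}. The third kind is bounded by Claims~\ref{cl:events},~\ref{cl:peers} and~\ref{cl:hits}. Recall that $L\le I=\eta S/(8\lambda)$ and $S\le U\le T$.

The number of upper neighbours with label $p_k(w)$ is at most
\[
\Big(1+\frac\eta2\Big)\frac U\lambda+I+L+\frac32\mu\cdot\frac{\eta^2U}{108}
\le\Big(1+\frac\eta2+\frac\eta8+\frac\eta8+\frac\eta8\Big)\frac U\lambda
=U'-\frac{\eta U}{8\lambda}\le U'-I .
\]
The number of peers with this label is at most
\[
\mu S+I+L+\frac32\mu\cdot34S\le\frac{468S}{\eta\lambda}+2I\le S'-I .
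\]
The number of lower neighbours with this label is at most
\[
\mu T+I+L+\frac32\mu\cdot16L\Gamma U\le\frac{225L\Gamma T}{\eta\lambda}+2I\le\frac{226L\Gamma T}{\eta\lambda}-I\le T'-I ,
\]
where the last step uses $A=\gamma\Gamma$ and $\gamma\ge226L/\eta$. This proves Theorem~\ref{th:degrees}.\qed

\section{Proof of Theorem~\ref{th:time}}
\label{sec:time}

During the first batch we have $\widehat G=p_0(E)$ and $|E|\le\tau\le I$. So (a), (b) and (c) hold during that batch. For later batches we use induction on $k$, with the following invariant.

\begin{invariant}
\label{inv:job}
At the start of batch $k+1$, all earlier jobs have finished, $p=p_{k-1}$, and $\widehat G=p_{k-1}(E)$.
\end{invariant}

The invariant holds for $k=1$. Assume that it holds for some $k\ge1$. Below, $E$ is the current edge set of $G$, and $v$ is the node on which $p_{k-1}$ and $p_k$ differ, if there is one.

\begin{claim}
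\label{cl:sandwich}
Throughout batch $k+1$, we have $\widehat G\subseteq p_{k-1}(E)\cup p_k(E)$. After each update of this batch, $p(E)\subseteq\widehat G$. Once job $k$ has finished, $p=p_k$ and $\widehat G=p_k(E)$.
\end{claim}

\begin{proof}
We add only lifts of current edges under $p_{k-1}$ or $p_k$, and we remove the lifts of an edge before the edge itself. This gives the first statement. Until stage~3 we have $p=p_{k-1}$, and this labelling is live, so all its lifts are present. If there is no node $v$, then we are done.

Otherwise, consider the end of stage~2 and an edge $e\in E$. If $e$ is not incident to $v$, then its two lifts coincide. If it is incident to $v$, then either it was present throughout stage~2 and was visited, or it was inserted while $p_k$ was live. In all cases $p_k(e)\in\widehat G$. So $p(E)\subseteq\widehat G$ still holds after stage~3.

The old copy of $v$ is incident to every edge of $p_{k-1}(E)\setminus p_k(E)$, and to no edge of $p_k(E)$. It gains no edges after stage~3. Hence stage~4 preserves $p_k(E)\subseteq\widehat G$ and ends with equality.
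\end{proof}

\begin{claim}
\label{cl:ab}
Properties (a) and (b) hold throughout batch $k+1$.
\end{claim}

\begin{proof}
We use the first statement of Claim~\ref{cl:sandwich}. A copy of a node $w$ is incident to at most one lift of each edge at $w$, except that it may be incident to two lifts of the edge $(w,v)$. This gives (a).

For (b), fix a copy $(w,i)$ and a type, and let $R\in\{U',S',T'\}$ be the bound for that type. The current graph differs from each of $G_{k-1}$ and $G_k$ in at most $2\tau$ edges. By Theorem~\ref{th:degrees}, each of the sets $p_{k-1}(E)$ and $p_k(E)$ therefore gives $(w,i)$ at most $R-I+2\tau$ inner neighbours of this type.

If $w=v$, then at most one of the two sets has edges at $(w,i)$. If $w\ne v$, then $p_k(E)$ adds at most one neighbour to those from $p_{k-1}(E)$, namely the new copy of $v$. So $(w,i)$ has at most $R-I+2\tau+1\le R$ inner neighbours of this type, by Observation~\ref{ob:par}.
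\end{proof}

\begin{claim}
\label{cl:finish}
Job $k$ finishes by the end of batch $k+1$.
\end{claim}

\begin{proof}
We bound the work that the job can do during this batch. Stage~1 takes $O((\tau+T)\log N)$ time. Stage~2 visits at most $3T+\tau$ neighbours. Stage~4 deletes at most $3T+1$ edges, by (a). Since $\tau\le T$, the job uses at most $(C/3)\,T\log N$ time if $C$ is large enough. So at most $\tau/3$ updates suspend it because of the time limit.

Since $U',S'\le T'$, property (b) bounds every inner degree by $3T'$. Each inner edge added in stage~2 is incident to the new copy of $v$. It either remains there or is removed by one of the $\tau$ updates of the batch. So stage~2 adds at most $3T'+\tau$ inner edges. Stage~4 deletes at most $3T'$ inner edges. As $\tau\le T'$, the job makes at most $7T'$ such changes. So at most $7\tau/20$ updates suspend it because of the limit on changes.

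Since $\tau/3+7\tau/20<\tau$, the job cannot be suspended in all $\tau$ updates of the batch.
\end{proof}

Claims~\ref{cl:sandwich} and~\ref{cl:finish} establish Invariant~\ref{inv:job} for $k+1$, which completes the induction.

It remains to check (c). We have $\tau\ge S/(2\lambda A)$, and $LT/S\le\gamma\le A$ by~\eqref{eq:hyp}. An update therefore takes time
\[
O\Big(\frac{T\log N}{\tau}+\log N\Big)=O\Big(\lambda A\cdot\frac{LT}{S}\Big)=O(\lambda A^2).
\]
The number of inner edges that it changes is at most
\[
\lceil20T'/\tau\rceil+2=O(A^2T/S)=O(A^3).
\]
Labels change only in stage~3, one at a time and at most once per batch. This proves Theorem~\ref{th:time}, and with it Theorem~\ref{th:main}.\qed

\end{document}
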